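\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\rnd}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cnt}{cnt}

\title{Deterministic Fully Dynamic Edge Connectivity\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains the exact edge connectivity $\lambda_G$ of an $n$-vertex graph $G$ under edge insertions and deletions in worst-case update time $n^{o(1)}$, for all values of $\lambda_G$. It also applies to multigraphs with polynomially many edges. The best previous bounds for unrestricted $\lambda_G$ were $\tO(n^{12/13})$ randomized and $n^{1+o(1)}$ deterministic for simple graphs, and $\tO(n^{3/2})$ for multigraphs.
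\end{abstract}

\section{Introduction}

The \emph{edge connectivity} $\lambda_G$ of an unweighted graph $G=(V,E)$ is the smallest number of edges that cross a partition of $V$ into two nonempty sets. In a static graph it can be computed in near-linear time, even deterministically \cite{Kar00,KT19,HLRW24}. We study the fully dynamic problem, where the $n$ vertices are fixed, edges are inserted and deleted one at a time, and $\lambda_G$ must be output after every change.

One line of work handles small connectivity. Using greedy tree packings, Thorup \cite{Tho07} obtained worst-case update time $\tO(\sqrt n)\cdot\lambda_{\max}^{O(1)}$, where $\lambda_{\max}$ bounds the connectivity and $\tO(\cdot)$ suppresses polylogarithmic factors. This was improved to $\tO(\lambda_{\max}^{5.5}\sqrt n)$ in \cite{dVC25}. Update time $n^{o(1)}$ is known in the worst case for $\lambda_G=(\log n)^{o(1)}$ \cite{JST24}, and with amortization for $\lambda_G\le 2^{O(\log^{3/4-c}n)}$ and any fixed $c>0$ \cite{EHL26}. Random sampling turns such algorithms into $(1+o(1))$-approximations for all $\lambda_G$ \cite{EHL25,EHL26}.

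A second line of work handles all values of $\lambda_G$ exactly, by contractions that require the graph to be simple. Goranci et al.\ \cite{GHNSTW23} obtained randomized update time $\tO(n)$. Kenneth-Mordoch and Krauthgamer \cite{KK25} simplified that result, added the bound $\tO(n^2/\lambda_G^2)$, and asked for update time $o(n)$ in the entire range. They recently answered their question with a randomized $\tO(n^{12/13})$ algorithm \cite{KK26}, which to our knowledge is the state of the art.

\subsection{Contributions}

We show that subpolynomial update time is possible for every value of $\lambda_G$, without randomization or amortization, and even with parallel edges.

\begin{theorem}\label{thm:main}
Let $G$ be an unweighted dynamic multigraph that never has more than $N$ vertices and edges in total. There is a deterministic algorithm that, after $N^{1+o(1)}$ preprocessing time, maintains $\lambda_G$ with worst-case update time $N^{o(1)}$. On request, it lists the edges of a minimum cut in time $(\lambda_G+1)N^{o(1)}$.
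\end{theorem}

For simple graphs one can take $N=n^2$, so the update time is $n^{o(1)}$. Table~\ref{tab:results} compares this with earlier bounds. The theorem covers polynomially bounded integer weights that change by $\pm1$ per update. It does not extend to arbitrary weighted updates unless the OMv conjecture fails (Appendix~\ref{app:weights}).

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\hline
Reference & Graphs & Type & Time per update and query\\
\hline
\cite{GHNSTW23} & simple & randomized & $\tO(n)$\\
\cite{KK25} & simple & randomized & $\tO(\min\{n,n^2/\lambda_G^2\})$\\
\cite{KK26} & simple & randomized & $\tO(\min\{n^{12/13},n/\lambda_G\})$\\
\cite{KK26} & simple & deterministic & $n^{1+o(1)}$\\
\cite{KK26} & multigraphs & deterministic & $\tO(n^{3/2})$\\
Theorem~\ref{thm:main} & multigraphs, $n^{O(1)}$ edges & deterministic & $n^{o(1)}$\\
\hline
\end{tabular}
\caption{Worst-case bounds for exact edge connectivity when $\lambda_G$ is unrestricted.}
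\label{tab:results}
\end{table}

\subsection{Future Work}

We have not optimized the $o(1)$ in the exponent, and it remains open whether polylogarithmic update time is possible. Our subpolynomial factors come from the expander hierarchy, from deterministic dynamic minimum spanning forests, and from the conversion to worst-case time.

\section{Proof of Main Theorem}\label{sec:main}

Karger's static algorithm \cite{Kar00} sparsifies $G$ into a \emph{skeleton}, packs spanning trees in the skeleton, and searches each tree for the best cut that crosses at most two of its edges. The algorithm of \cite{KK26} keeps such trees for $\Theta(\lambda_G)$ updates before rebuilding them, and repeats the search at every query. We instead maintain all three steps under updates.

The main obstacle is that replacing a single tree edge may change the tree paths of almost all edges of $G$. We overcome it by replacing each tree with a few \emph{frames}. These are trees with extra nodes, one of which still meets a minimum cut in at most two edges, and in which a replacement affects only about $\lambda_G$ paths on average. Since the skeleton changes only about once per $\lambda_G$ updates, we can afford to delete and reinsert these paths one by one. A final data structure maintains the best pair of tree edges under such path updates.

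\paragraph{Notation.}
All graphs may have parallel edges, and auxiliary graphs may gain and lose isolated vertices. We write $\cut_G(S)$ for the number of edges leaving $S$, and identify vertex sets with $\{0,1\}$-labelings. We assume that $N$ is sufficiently large, and write $\hO(x)$ for a quantity bounded by $x\cdot N^{o(1)}$, also when $x<1$.

\paragraph{Batches.}
Let $d=\lceil\log\log N\rceil$. A \emph{batch algorithm} starts from the graph with no edges and receives $d$ batches of updates, one after the other. Their sizes are at most given bounds $b_1\ge\dots\ge b_d\ge1$, where $N\le b_1\le\hO(N)$. The algorithm may read its state after any earlier batch, and has to answer only for the final graph. We write $b$ for the bound of the current batch, and charge initialization to the first batch. The next lemma is a form of a known reduction \cite{NSW17,JS21}, and is proved in Appendix~\ref{app:tools}.

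\begin{lemma}\label{lem:batch}
A deterministic batch algorithm that spends $\hO(b)$ time on each batch yields a deterministic fully dynamic algorithm with preprocessing time $\hO(N)$ and worst-case update time $\hO(1)$.
\end{lemma}

Fix a power of two $\Lambda\le N$. A run of $d$ batches is \emph{good} if its final graph satisfies $\Lambda\le\lambda_G<2\Lambda$. Nothing is assumed about the intermediate graphs. Our first ingredient, proved in Section~\ref{sec:skeleton}, is a skeleton that changes slowly.

\begin{lemma}[Skeleton]\label{lem:skeleton}
There are an integer $s$ with $1\le\Lambda/s\le\hO(1)$ and a deterministic batch algorithm that maintains a graph $H$ on a superset of $V$, in which every edge has an endpoint in $V$, such that:
\begin{enumerate}
\item After every batch, $\cut_G(X\cap V)\le s\cdot\cut_H(X)$ for all $X\subseteq V(H)$.
\item At the end of a good run, $s\lambda_H\ge\lambda_G$, and every minimum cut of $G$ has the form $X\cap V$ with $s\cdot\cut_H(X)\le1.1\lambda_G$.
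\item In a good run, each batch takes $\hO(b)$ time and changes $\hO(b/\Lambda)$ edges of $H$.
\end{enumerate}
\end{lemma}

We pack trees greedily, as in \cite{TK00,Tho07}. Appendix~\ref{app:tools} proves the version that we need.

\begin{lemma}[Packing]\label{lem:packing}
For $k=\hO(1)$, one can deterministically maintain $k$ spanning forests of a dynamic graph of size $\hO(N)$ in worst-case update time $\hO(1)$, so that every edge of a component with edge connectivity at least $\lambda$ lies in at most $2.1k/\lambda+21\ln N$ of the forests.
\end{lemma}

\begin{definition}[Frame]
A \emph{frame} for a graph $G$ is a forest $F$ on a superset of $V(G)$, with each edge marked \emph{rigid} or \emph{flexible}, in which the endpoints of every edge of $G$ are connected. Thus every edge of $G$ has a path in $F$. Let $\load_G(e)$ be the number of these paths that contain $e$, and $\load_G(e,f)$ the number that contain both $e$ and $f$. The \emph{value} of an edge $e$ is $\load_G(e)$. The value of two distinct edges $e,f$ of one tree is $\load_G(e)+\load_G(f)-2\load_G(e,f)$.
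\end{definition}

In both cases, the value counts the edges of $G$ that cross the partition defined by the chosen edges of $F$. We regard changing a mark as removing the edge and inserting a new one. The next two lemmas are proved in Sections~\ref{sec:frames} and~\ref{sec:respect}.

\begin{lemma}[Frames]\label{lem:frames}
Let $c=\hO(1)$ be a positive integer, and let a graph $H$ and a spanning forest $T$ of $H$ undergo $d$ batches of total size $\hO(N)$. One can deterministically maintain $\hO(1)$ frames for $H$ such that:
\begin{enumerate}
\item Every flexible edge $e$ is parallel to an edge of $H$ and has $\load_H(e)=\hO(1)$.
\item If $H$ is connected, $\cut_H(X)\le c$ and $\cut_T(X)\le2$, then in some frame the labeling $X$ extends to one that is crossed by no rigid edge and by at most two flexible edges.
\item A batch that changes $t$ edges of $H$ and $T$ takes $\hO(t+1)$ time and changes $\hO(t)$ frame edges. The removed frame edges have total $\load_H$ at most $\hO(t)$, measured before the batch.
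\end{enumerate}
\end{lemma}

\begin{lemma}[2-Respecting Cuts]\label{lem:respect}
Let $G$ and a frame $F$ for $G$ undergo $d$ batches of total size $\hO(N)$, and suppose that after each batch all flexible edges have load $\hO(\Lambda)$. There is a deterministic algorithm that after each batch returns a flexible edge or a pair of flexible edges of one tree, together with its value (or $\infty$ if no edge is flexible). This value is at most that of every flexible edge, and of every flexible pair with $\load_G(e,f)\ge\Lambda/2$.

A batch takes time $\hO(b+r+\Lambda t)$ if it changes $t$ edges of $F$ and the removed edges of $F$ had total load $r$. The edges of $G$ that cross the returned cut can be listed in time $\hO(\Lambda)$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:batch} it suffices to give a batch algorithm. A spanning forest from Lemma~\ref{lem:packing} detects the case $\lambda_G=0$. For every power of two $\Lambda\le N$ we run the procedure below, and abandon it if it exceeds the time bound of a good run. We show that it never returns less than $\lambda_G$, and that it returns $\lambda_G$ in a good run. The smallest answer is then correct.

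\paragraph{The procedure.}
Maintain the skeleton $H$. Let $c=\lceil3\Lambda/s\rceil$, maintain $k=\lceil40c\ln N\rceil$ forests of $H$ by Lemma~\ref{lem:packing}, and apply Lemma~\ref{lem:frames} to each forest. By Lemma~\ref{lem:skeleton}(1), every resulting frame is also a frame for $G$, and $\load_G(e)\le s\cdot\load_H(e)$ for each of its edges.

We adjust the marks to exclude cuts that have only extra nodes on one side. A \emph{junction} is a component of the rigid edges, possibly a single node, that contains no vertex of $V$. If a junction is incident to exactly one or two flexible edges, we make one of them rigid. Every flexible edge has an endpoint in $V$, so these adjustments are independent of each other. A change to the frame affects $O(1)$ junctions, which we find by keeping the rigid edges in dynamic trees. Finally, we apply Lemma~\ref{lem:respect} to every adjusted frame and return the smallest value.

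\paragraph{Correctness.}
After the adjustment, a junction that is incident to a flexible edge is incident to at least three, and each of them leads to a vertex of $V$. Hence, deleting one or two flexible edges from a tree leaves only parts that meet $V$. The value of every flexible edge or pair is therefore at least $\lambda_G$.

Now suppose that the run is good, and let $X$ extend a minimum cut as in Lemma~\ref{lem:skeleton}(2). Then $\cut_H(X)\le\min\{c,1.1\lambda_H\}$, so the $k$ trees cross $X$ at most $2.31k+21c\ln N<3k$ times in total. One of them crosses it at most twice, and Lemma~\ref{lem:frames}(2) applies. Its conclusion survives the adjustment: give each adjusted junction the label found across its newly rigid edge, which does not increase the number of crossing edges. So some flexible edge or pair has value $\lambda_G$. If it is a pair $e,f$, then
\[
2\load_G(e,f)=\load_G(e)+\load_G(f)-\lambda_G\ge\lambda_G\ge\Lambda .
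\]
In either case Lemma~\ref{lem:respect} returns $\lambda_G$, and can list the cut in time $\hO(\lambda_G)$.

\paragraph{Time complexity.}
In a good run, a batch changes $\hO(b/\Lambda)$ edges of $H$, hence of the forests, hence of the frames. The removed frame edges have total $\load_G$ at most $s\cdot\hO(b/\Lambda)=\hO(b)$, and flexible edges have load $\hO(\Lambda)$. All steps therefore take $\hO(b)$ time.\qed

\section{Dynamic Expander Hierarchy}\label{sec:hierarchy}

Both the skeleton and the frames are derived from the expander hierarchy of Goranci, R\"acke, Saranurak and Tan \cite{GRST21}. We need explicit guarantees for each batch, so we prove a suitable version here.

Let $Y$ be a rooted forest whose leaves are the vertices of a graph $B$. For a node $x$, let $V(x)$ be the set of leaves below it, and let $\deg(x)=\cut_B(V(x))$. Every node counts as its own ancestor. The \emph{route} of an edge of $B$ is the path in $Y$ between its endpoints, so the edge above $x$ lies on $\deg(x)$ routes. A batch \emph{reroutes} an edge if it inserts it, deletes it, or changes its route. In a labeling of $Y$, a node is \emph{flipped} if its label differs from that of its parent.

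\begin{lemma}[Hierarchy]\label{lem:hierarchy}
There is a power of two $\kappa=N^{o(1)}$, $\kappa\ge\max\{d,1000\}$, such that for a graph $B$ undergoing $d$ batches of total size $\hO(N)$ one can deterministically maintain $Y$ with the following properties.
\begin{enumerate}
\item Every node has at most $\kappa$ ancestors, and $\deg(x)=0$ if and only if $x$ is a root.
\item For every node $z$, every $S\subseteq V(z)$ extends to a labeling of the subtree of $z$ whose flipped nodes have total degree at most $\kappa\,|E_B(S,V(z)\setminus S)|$.
\item A batch of $t$ updates takes $\hO(t+1)$ time and reroutes $\hO(t)$ edges.
\end{enumerate}
\end{lemma}

Fix $w\ge1$. For a vertex set $U$ and $v\in U$, let $\mu_U(v)$ be the number of edges from $v$ to $U$ plus $w$ times the number of edges from $v$ that leave $U$. Call $U$ \emph{$\psi$-linked} if $|E(A,U\setminus A)|\ge\psi\min\{\mu_U(A),\mu_U(U\setminus A)\}$ for all $A\subseteq U$.

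\begin{theorem}[{\cite[Theorem 3.2]{Li21}}]\label{thm:li}
Let $r\ge1$, $\phi\le\beta\le(\log n)^{-O(r^4)}$ and $w=\beta/\phi$. A graph with $n$ vertices and $m$ edges can be partitioned into $\phi$-linked sets, with at most $(\log n)^{O(r^4)}\phi m$ edges between different sets, in deterministic time $m^{1+O(1/r)}+\tO(m/\phi^2)$.
\end{theorem}

We take $r=d$, $\phi=2^{-\lceil\sqrt{\log N}\rceil}$, and a sufficiently small power of two $\beta=2^{-O(d^5)}$. On graphs of size $N^{O(1)}$, the theorem then takes $\hO(m)$ time and leaves at most $m/w$ edges between the sets.

It can also partition a subset $P$ of a graph into $\phi$-linked sets, in time $\hO(\mu_P(P))$ and with at most $\mu_P(P)/w$ edges between them. To do so, replace each edge leaving $P$ by $w$ pendant edges, apply the theorem, and discard the pendant vertices.

The following repair step adapts the pruning arguments of \cite{NSW17,SW19,GRST21}.

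\begin{lemma}\label{lem:prune}
Let $U$ be $\psi$-linked, where $\psi$ is a power of two with $N^{-o(1)}\le\psi\le1/w$, and let $\mu=\mu_U$. Suppose that $t\le N^{O(1)}$ edges incident to $U$ are then inserted or deleted. In time $\hO(t)$ one can find $P\subseteq U$ such that $\mu(P)=O(t/\psi)$, there are $O(t)$ edges between $P$ and $U\setminus P$, and $U\setminus P$ is $2^{-O(d)}\psi$-linked in the new graph.
\end{lemma}

\begin{proof}
We work with the old edges inside $U$ that were not deleted. Call $A$ \emph{light} if $\mu(A)\le\mu(U)/2$. We keep a set $W$, integer supplies $r(v)$ and a number $\eta$ such that
\[
\Phi(A):=|E(A,W\setminus A)|+r(A)\ \ge\ \eta\mu(A)\qquad\text{for all light }A\subseteq W .
\]
Initially $W=U$, $\eta=\psi$, and $r(v)$ counts the updated edges at $v$. Denote the initial $\Phi$ by $\Phi_0$. Let $K=\lceil N^{1/d}\rceil\ge8$, and repeat the following round while $r(W)>0$.

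Give the edges inside $W$ unit capacity, and let each vertex $v$ absorb up to $\eta\mu(v)/2$ units. Compute blocking flows until all vertices within residual distance $\lceil2K/\eta\rceil$ of unsent supply are saturated. Saturated vertices have total weight $\mu$ at most $2r(W)/\eta$, and only their edges are scanned, so this takes $\hO(r(W))$ time. One of these distance layers has weight at most $r(W)/K$. Let $Q$ be the union of the layers up to and including it ($Q=\emptyset$ if all supply was sent). Put $W'=W\setminus Q$, and let $r'(v)$ count the edges from $Q$ to $v\in W'$ that have residual capacity towards $v$. Then $r'(W')\le r(W)/K$.

All other edges from $Q$ to $W'$ carry one unit out of $Q$, so $|E(Q,W')|\le r(W)+2r'(W')$. For light $A\subseteq W'$, flow conservation gives
\[
r(A)+|E(Q,A)|-2r'(A)\le|E(A,W'\setminus A)|+\eta\mu(A)/2 .
\]
Defining $\Phi'$ from $W'$ and $r'$, we get $\Phi(A)\le2\Phi'(A)+\Phi(A)/2$, that is, $\Phi(A)\le4\Phi'(A)$. We continue with $W'$, $r'$ and $\eta/4$.

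The supply vanishes after $O(d)$ rounds. Let $P=U\setminus W$ at that point. The two size bounds follow by summing geometric series. Every partition of $W$ has a light side $A$, and then $|E(A,W\setminus A)|\ge2^{-O(d)}\Phi_0(A)$. Moreover, $\Phi_0(A)$ counts the inserted edges at $A$ and the edges from $A$ to $P$. So in the new graph $\mu_W(A)\le\mu(A)+w\Phi_0(A)\le2\Phi_0(A)/\psi$, which proves linkedness.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hierarchy}]
We keep graphs $B_0=B,B_1,\dots$, the last of which has no edges. The non-isolated vertices of $B_i$ are partitioned into linked \emph{clusters}. The vertices of $B_{i+1}$ are these clusters, and its edges are the edges between them. The parent of a vertex in $Y$ is its cluster, and isolated vertices are roots.

A batch is processed bottom-up. Suppose that $B_i$ receives $t_i$ updates. Apply Lemma~\ref{lem:prune} to each affected cluster, drop isolated vertices from their clusters, and discard empty clusters. What remains of a cluster keeps its identity. Let $P$ be the set of non-isolated vertices that now have no cluster, and partition $P$ into new $\phi$-linked clusters. A cluster is pruned at most $d$ times, so all clusters are always $\psi$-linked for some $\psi=2^{-O(d^2)}\phi$.

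In the new graph, $\mu_P(P)=O(t_i/\psi+wt_i)=O(t_i/\psi)$. Apart from the $t_i$ updated edges, three kinds of edges change in $B_{i+1}$: the $O(t_i/(\psi w))$ edges by which a pruned vertex left its old cluster, the $O(t_i)$ edges from a pruned vertex to what remains of that cluster, and the $O(t_i/(\psi w))$ edges between new clusters. Hence $t_{i+1}\le\rho t_i$, where $\rho=O(1/(\psi w))=2^{O(d^5)}$.

Above the old top level, each level has at most a $2/w$ fraction of the edges of the previous one. The depth therefore grows by $O(\sqrt{\log N})$ per batch and is at most $\ell=O(d\sqrt{\log N})$. In particular $\rho^\ell=N^{o(1)}$. An edge is rerouted only if it is updated or is incident to $P$ at some level. This proves (1) and (3).

For (2), go up from the leaves, and give each cluster $U$ the label that has the larger weight $\mu_U$ among its members. Let $c_i$ be the number of bichromatic edges of $B_i$ with both endpoints below $z$. By linkedness, the flipped vertices of $B_i$ have total weight, and hence total degree, at most $c_i/\psi$. At most $c_i/(\psi w)$ of their edges leave their clusters, so $c_{i+1}\le(1+1/(\psi w))c_i$. Summing over the levels gives $N^{o(1)}c_0$.
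\end{proof}

\section{Dynamic Skeleton}\label{sec:skeleton}

In this section we prove Lemma~\ref{lem:skeleton}. As in Li's static construction \cite{Li21}, we approximate the cuts that have a short description in the hierarchy, and add light edges that make all other cuts large. We replace his pessimistic estimators by a local rounding rule.

\begin{lemma}[Lazy Rounding]\label{lem:round}
Fix a unit $s>0$, and let $x\ge0$ be a number that starts at $0$ and changes in at most $d$ steps. One can maintain an integer $\rnd x\ge0$ with $x-3ds\le s\rnd x\le x$, such that a step that changes $x$ by $\Delta$ changes $\rnd x$ by at most $3d|\Delta|/s$.
\end{lemma}

\begin{proof}
Keep a copy $\tilde x$, and set it to $x$ only after steps with $|\Delta|\ge s$. Then $|\tilde x-x|\le ds$, so $\rnd x=\max\{0,\lfloor\tilde x/s\rfloor-d\}$ satisfies the inequalities. It changes only if $|\Delta|\ge s$, and then by at most $|\Delta|/s+d+1$.
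\end{proof}

\subsection{Construction}

If $\Lambda<\kappa^{23}$, take $H=G$ and $s=1$. Otherwise let $s=\Lambda/\kappa^{23}$ and $\theta=\kappa^{18}s$, and round with unit $s$. Maintain the hierarchy $Y$ of $G$, and keep the Euler tours of its trees concatenated in a balanced search tree. This orders $V$ so that every $V(x)$ is an interval. Adding or removing an edge of $Y$ changes $O(1)$ pairs of consecutive vertices.

Each edge of $G$ has two \emph{ports}, one at each endpoint, and both are \emph{owned} by the top node of its route. We partition the ports of each owner into \emph{blocks}, by the following steps at the end of each batch.
\begin{enumerate}
\item Remove the ports of rerouted edges from their blocks.
\item Dissolve a block if it is empty, if it lost at least $\theta/(2d)$ ports in this batch, or if two consecutive vertices of its span (defined next) are no longer consecutive.
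\item For each owner, sort its unassigned ports by the vertex order, and divide this list into blocks of $\theta$ ports and at most one smaller, \emph{short} block. The \emph{span} of a new block is the interval from its first vertex to its last, and its \emph{representative} is its first vertex. Both stay fixed until the block is dissolved.
\end{enumerate}
Each owner has at most $d$ short blocks, and every other block $a$ has size $\theta/2\le|a|\le\theta$. A consecutive pair lies in at most $\kappa^2$ spans: in each batch it has at most $\kappa$ possible owners, and each of them creates at most one span containing the pair.

For distinct blocks $a,a'$, let $n_{aa'}$ be the number of edges with one port in each, and define
\[
\varepsilon_{aa'}=n_{aa'}-s\rnd{n_{aa'}},\qquad
r_a=\frac{|a|}{\kappa^2}+\sum_{a'\ne a}\varepsilon_{aa'},\qquad
\varepsilon_a=r_a-s\rnd{r_a}.
\]
All the errors $\varepsilon$ lie in $[0,3\kappa s]$. Let $p_z$ be the number of ports owned by $z$, and call $z$ \emph{large} if $s\rnd{p_z}\ge\kappa^8\theta$. An owner that is not large has at most $2\kappa^8\theta$ ports, and hence at most $5\kappa^8$ blocks.

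The vertices of $H$ are $V$ and one \emph{hub} for each large owner. Its edges, omitting loops, are:
\begin{itemize}
\item $\kappa^{21}$ \emph{order edges} between every two consecutive vertices of $V$;
\item $\rnd{n_{aa'}}$ \emph{pair edges} between the representatives of every two blocks $a,a'$;
\item $\rnd{r_a}$ \emph{star edges} from the representative of each block $a$ of a large owner to that owner's hub.
\end{itemize}

\subsection{Correctness}

Fix a labeling $\sigma$ of $H$, and let $A$ be the number of bichromatic consecutive pairs. A block is \emph{split} if its span is not monochromatic, so at most $\kappa^2A$ blocks are split. For an owner $z$, let $D_z$ be the sum of $n_{aa'}$ over the pairs of its blocks whose representatives have different labels. Let $H_z$ be $s$ times the number of its pair and star edges that cross $\sigma$. The ports of an unsplit block have the label of its representative, and thus
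\begin{equation}\label{eq:cuts}
\Big|\cut_G(\sigma)-\sum_zD_z\Big|\le\theta\kappa^2A=\kappa^{20}sA,
\qquad
s\cdot\cut_H(\sigma)=\kappa^{21}sA+\sum_zH_z .
\end{equation}
If $z$ is not large, then summing the errors over its pairs of blocks gives
\begin{equation}\label{eq:small}
0\le D_z-H_z\le40\kappa^{17}s .
\end{equation}
If $z$ is large, let $W_z$ be the set of its blocks whose representative disagrees with the hub. The star edges of $a\in W_z$ make up for all the errors $\varepsilon_{aa'}$, so
\begin{equation}\label{eq:large}
H_z-D_z=\sum_{a\in W_z}\Big(\frac{|a|}{\kappa^2}-\varepsilon_a+\sum_{a'\in W_z\setminus\{a\}}\varepsilon_{aa'}\Big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:skeleton}(1)]
Only short blocks can contribute a negative term to \eqref{eq:large}, and they contribute at least $-3\kappa^2s$ in total. Together with \eqref{eq:small}, this gives $D_z-H_z\le40\kappa^{17}s$ for every $z$. If $D_z>0$, then $z$ has a split block or $V(z)$ contains a bichromatic consecutive pair, and there are at most $2\kappa^2A$ such owners. By \eqref{eq:cuts},
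\[
\cut_G(\sigma)\le\sum_zH_z+(80\kappa^{19}+\kappa^{20})sA\le s\cdot\cut_H(\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:skeleton}(2)]
If $\sigma$ is not constant on $V$, then $s\cdot\cut_H(\sigma)\ge\lambda_G$ by part (1). Any other nonconstant labeling cuts all star edges of some hub. Its owner has at least $\kappa^8/2$ blocks that are not short, each with $\rnd{r_a}\ge\kappa^{16}/4$, so $s\cdot\cut_H(\sigma)\ge\kappa\Lambda/8>\lambda_G$. Hence $s\lambda_H\ge\lambda_G$.

Since $G$ is connected, $Y$ is a tree. Extend a minimum cut to $Y$ by Lemma~\ref{lem:hierarchy}(2), and give each hub the label of its owner. The flipped nodes have total degree at most $2\kappa\Lambda$, and each has degree at least $\Lambda$. So there are at most $2\kappa$ of them, and $A\le4\kappa$.

We next bound $W=\sum_z|W_z|$. At most $4\kappa^3$ blocks are split. In an unsplit block of $W_z$, every port disagrees with $z$, so the path from its vertex up to $z$ passes through a flipped node other than $z$. There are at most $2\kappa\Lambda$ such ports overall, and their owners are among the at most $2\kappa^2$ ancestors of flipped nodes. Counting short blocks separately,
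\[
W\le4\kappa^3+\frac{2\kappa\Lambda}{\theta/2}+2\kappa^2d\le5\kappa^6 .
\]
Now \eqref{eq:cuts}--\eqref{eq:large} give
\[
s\cdot\cut_H(\sigma)-\lambda_G\le(\kappa^{21}+\kappa^{20})sA+\kappa^{16}sW+3\kappa sW^2\le10\kappa^{22}s\le\Lambda/10 .\qedhere
\]
\end{proof}

\subsection{Time Complexity}

\begin{proof}[Proof of Lemma \ref{lem:skeleton}(3)]
We first show that a batch adds or removes only $\hO(b/\Lambda)$ edges of $Y$. All routes through such an edge belong to rerouted edges, so the bound holds for those that lie on at least $\Lambda/2$ routes. Now let $x$ be a non-root with $\deg(x)<\Lambda/2$ just before or just after the batch. As the run is good, $V(x)$ is left by at least $\Lambda/2$ of the at most $db$ edges inserted from this batch on. Each edge leaves at most $2\kappa$ sets of a hierarchy, so there are $O(\kappa db/\Lambda)$ such nodes.

Consequently $\hO(b/\Lambda)$ consecutive pairs and order edges change. This includes the first batch, since $n\le2N/\Lambda$ in a good run. Each broken pair dissolves at most $\kappa^2$ blocks of size at most $\theta\le\Lambda$. To find them, we binary search the blocks that each possible owner created in each earlier batch, using the order at that time. A block dissolved for its losses has at most $2d$ times as many ports as it lost. In total, $\hO(b)$ ports enter or leave blocks.

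The numbers $n_{aa'}$, $|a|$ and $p_z$ thus change by $\hO(b)$ in total. By Lemma~\ref{lem:round} so do the numbers $r_a$, and all rounded values change by $\hO(b/s)$ in total. In particular, $\hO(b/s)$ owners become or cease to be large. Each of them has at most $2p_z/s$ star edges, and has $p_z=\hO(s)$ either before or after the batch. Altogether $\hO(b/s)=\hO(b/\Lambda)$ edges of $H$ change. The work is $\hO(1)$ per moved port and changed edge.
\end{proof}

\section{Dynamic Frames}\label{sec:frames}

In this section we prove Lemma~\ref{lem:frames}. Inside each cluster of a hierarchy we take a spanning tree that crosses the target cut only in edges of $T$. We break that tree into small pieces, and tie every piece to a common core by one edge. Small pieces keep the loads low, and trying all the choices of a tie ensures that one choice respects the cut. The ties play a role similar to that of the contracted edges in star contraction \cite{AEGLMN22,KK25}.

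\subsection{Construction}

Set $q=5\kappa c$, $D=3\kappa q$ and $Q=\kappa D+1$. Let $B$ be $H$ together with $q$ additional \emph{tree copies} of every edge of $T$, and maintain the hierarchy $Y$ of $B$. Since $T$ is a spanning forest, every non-root of $Y$ has degree at least $q$. By Lemma~\ref{lem:hierarchy}(2), every cut of every induced graph $B[V(z)]$ therefore has at least $q/\kappa=5c$ edges.

Call a node of $Y$ \emph{high} if its degree exceeds $D$, and \emph{low} otherwise. The \emph{core} of a low internal node $z$ consists of $z$ and the nodes reached from it by descending through high nodes only. The \emph{atoms} of $z$ are the low children of nodes in its core. Let $B_z$ be obtained from $B[V(z)]$ by contracting $V(x)$ for every atom $x$ and deleting loops. Its vertices are the atoms of $z$ and the high leaves in its core.

Let $B^*$ be the disjoint union of the graphs $B_z$. Every edge of $B$ occurs once in $B^*$, and the components of $B^*$ are the graphs $B_z$, which are $5c$-edge-connected or single vertices. Maintain $k=\lceil40c\ln N\rceil$ spanning forests of $B^*$ by Lemma~\ref{lem:packing}.

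Fix one such forest $F^*$. Deleting the high leaves from $F^*$ leaves a forest on the atoms with maximum degree at most $D$. Partition it into connected \emph{pieces} of at most $DQ$ atoms, so that each piece has at least $Q$ atoms (it is \emph{full}) or is an entire component. Number the atoms within each piece. For every $j\in[Q]$ we form a frame on the nodes of $Y$, consisting of:
\begin{itemize}
\item the edge of $Y$ above every high node;
\item the edges of $F^*$ inside pieces, each joining its original endpoints in $B$;
\item one \emph{tie} for each piece. For a full piece, this is the edge of $Y$ above its $j$-th atom. For any other piece, it is an edge of $F^*$ to a high leaf, again with its original endpoints, if there is one. If there is none, the piece is all of some $B_z$; we call $z$ \emph{tiny}, and take the edge of $Y$ above the first atom.
\end{itemize}
Edges taken from $Y$ are rigid, and edges taken from $B$ are flexible. There are $kQ=\hO(1)$ frames.

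By induction, the descendants of each low node $z$ induce a tree in the frame. Indeed, the core is a tree, each piece joins the trees of its atoms into one tree, and the tie attaches that tree to the core. Roots are low, so we have defined a frame for $B$, and hence for $H$.

\subsection{Correctness}

\begin{claim}\label{clm:load}
Let $L=D^2Q$. In each frame, the edge above a high node $x$ has $\load_B$ at most $\kappa L+(L+1)\deg(x)$, and every other edge has $\load_B$ at most $\kappa L$.
\end{claim}

\begin{proof}
At most $L$ edges of $B^*$ are incident to a piece. Remove an edge $g$ from the frame, and count the edges of each $B_z$ whose endpoints become separated. There are none unless $g$ lies in the tree induced by the descendants of $z$, which happens for at most $\kappa$ nodes $z$.

If $g$ is not in the core of $z$, then it lies within the tree of a single piece or is the tie of that piece. Everything outside this piece stays connected, so at most $L$ edges are separated.

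Otherwise $g$ is the edge above a high node $x$ in the core, and this happens for only one $z$. If a piece has an atom below $x$ but is tied elsewhere, or is tied to the subtree of $x$ but has an atom elsewhere, then the piece or its tie contains an edge of $B$ leaving $V(x)$. There are thus at most $\deg(x)$ such pieces. Every separated edge leaves $V(x)$ or is incident to one of these pieces.
\end{proof}

This proves part (1) of Lemma~\ref{lem:frames}.

\begin{proof}[Proof of Lemma \ref{lem:frames}(2)]
At most $c$ edges of $B$ that are not tree copies cross $X$. They occur in at most $c\,(2.1k/(5c)+21\ln N)<k$ forests, so some $F^*$ contains none of them. A forest contains at most one copy of each edge of $T$. Hence, in every frame built from $F^*$, at most two flexible edges cross $X$.

Since $\cut_B(X)\le c+2q\le3q$, the labeling $X$ extends to $Y$ with flipped nodes of total degree at most $D$. No high node is flipped, so every core is monochromatic. Call a node \emph{bad} if it is an ancestor of a flipped node. There are at most $\kappa D<Q$ bad nodes, so for some $j$ no full piece has a bad $j$-th atom. Use this frame.

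Finally, going bottom-up, give the core of each tiny $z$ the label of its first atom. Such a core contains no leaf, so the labeling still extends $X$. Now no core edge is crossed, and neither is the tie of a tiny node. The subtree of an atom that is not bad was monochromatic and agreed with its parent, and the relabeling does not alter it. The core of a node with a full piece is not relabeled either. So the ties of full pieces are not crossed.
\end{proof}

\subsection{Time Complexity}

\begin{proof}[Proof of Lemma \ref{lem:frames}(3)]
The batch makes $\hO(t)$ updates to $B$, so it reroutes $\hO(t)$ edges. Only the $\hO(t)$ nodes on their old and new routes can change their parent or degree. The endpoints of an edge in $B^*$ are determined by its route and by which nodes on the route are high. A node that switches between high and low has at most $D$ unchanged routes through the edge above it. Thus $B^*$, and hence each $F^*$, undergoes $\hO(t)$ changes.

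We maintain the pieces in the manner of \cite{Fre85}, handling one edge change at a time, deletions first. While a piece with fewer than $Q$ atoms is adjacent to another piece, merge the two. If a piece has more than $DQ$ atoms, split it at an edge that leaves at least $Q$ atoms on both sides; the edge from a centroid to its largest branch will do. One change causes $O(1)$ merges and splits. We recompute the frame edges of every piece that changed, is incident to a changed edge of $F^*$, or has an atom with a new parent. This costs $\hO(1)$ per piece, so the time and the number of changed frame edges are as claimed.

By Claim~\ref{clm:load}, it remains to bound the total old degree of the high nodes $x$ whose edge is removed. Either this edge left $Y$, and then all $\deg(x)$ routes through it changed, or $x$ became low, and then all but at most $D$ of them changed. A route has at most $2\kappa$ edges, so these degrees sum to $\hO(t)$.
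\end{proof}

\section{Dynamic 2-Respecting Cuts}\label{sec:respect}

In this section we prove Lemma~\ref{lem:respect}. We use two ideas from static algorithms \cite{MN20,GMW21}: only pairs of tree paths that share many edges of $G$ matter, and the values in such a pair form a Monge matrix. Our task is to maintain the minima of all these matrices, although a single update may change many of them.

We identify each edge of $G$ with its path in $F$, and process a batch in three phases. Phase I deletes the paths of deleted edges, and all paths through frame edges that are about to be removed. Phase II changes $F$. Phase III inserts the missing paths. There are $O(b+r)$ path updates, no stored path changes in Phase II, and flexible edges have load $\hO(\Lambda)$ throughout.

We store a path as the pair of positions of its endpoints in an Euler tour of the frame at the time of its insertion. Each of the $O(d)$ versions of the frame has its own dynamic two-dimensional range tree. In each version, the paths through one or two given edges form $O(1)$ rectangles. So we can compute $\load(e)$ and $\load(e,f)$ in time $\hO(1)$, and list the paths through an edge in time $\hO(1)$ each.

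We also keep $F$ in standard dynamic trees \cite{ST83,AHLT05}. In time $\hO(1)$, these intersect two paths, select the $i$-th flexible edge of a path, add $\pm1$ to the loads on a path, and find the least load of a flexible edge on a path. They also maintain the minimum of $\load(e)+\mathrm{key}(e)$ over all flexible edges, for keys that we may set.

\subsection{Segments and Boxes}

Attach a pendant rigid edge to every node of $F$, and maintain top trees for $F$ \cite{AHLT05}. A top tree is a binary hierarchy of connected edge sets, called \emph{clusters}, whose leaves are the single edges and whose root is a whole tree. Each cluster has at most two \emph{boundary} nodes, namely nodes incident to an edge outside it; its other nodes are \emph{interior}. The depth is $O(\log N)$, and a link or cut changes $O(\log N)$ clusters in $O(\log N)$ worst-case time.

Let $\pi(C)$ be the path between the boundary nodes of $C$, or $\emptyset$ if there are fewer than two. Viewing paths as edge sets, we have:
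\begin{equation}\label{eq:top}
\text{if no endpoint of a path $p$ is interior to $C$, then $p\cap C$ is $\emptyset$ or $\pi(C)$.}
\end{equation}
In particular, this applies when $p$ is the path of an ancestor of $C$.

A \emph{segment} is a path $X=\pi(C)$ that contains a flexible edge, and $C(X)$ denotes the lowest cluster with this path. Every flexible edge is a segment, and by \eqref{eq:top} any two segments are nested or disjoint. If $X$ is not a single edge, then it is the union of two nonempty \emph{halves}, the paths of the children of $C(X)$.

The \emph{parts} of a path $p$ are the maximal segments contained in $p$. Only $O(\log N)$ clusters have an endpoint of $p$ in their interior, so by \eqref{eq:top} there are $O(\log N)$ parts, and they can be found in time $\hO(1)$. Let $h=O(\log N)$ bound both the number of parts of a path and the number of segments through an edge.

A \emph{box} is a pair $\{X,X'\}$ of disjoint segments on a common path, and its \emph{hull} is the shortest such path. Its \emph{value} is the least value of a flexible pair $e\in X$, $f\in X'$. Let $\cnt(X,X')$ be the number of stored paths that have both $X$ and $X'$ as parts. We round these counters by Lemma~\ref{lem:round}, with the $3d$ phases as steps and with unit $u=\Lambda/(20dh^2)$. A box is \emph{active} if $X,X'$ are the halves of a segment, or if $\rnd{\cnt(X,X')}>0$. The set of active boxes is revised only at the end of a phase.

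\begin{claim}\label{clm:active}
At the end of each phase, every flexible pair with $\load(e,f)\ge\Lambda/2$ has $e\in X$ and $f\in X'$ for some active box. Moreover, every flexible edge lies in the hulls of $\hO(1)$ active boxes.
\end{claim}

\begin{proof}
If a segment contains both $e$ and $f$, take the halves of the smallest one. Otherwise, every path through $e$ and $f$ has distinct parts $X\ni e$ and $X'\ni f$. There are at most $h^2$ choices for these, so one has $\cnt(X,X')\ge\Lambda/(2h^2)=10du$. The rounding error is at most $9du$, so this box is active.

A flexible edge $g$ lies in at most $h$ hulls that are segments. Any other active box with $g$ in its hull has a count of at least $u$, and all the paths counted contain $g$. A path is counted for at most $h^2$ boxes, so there are at most $h^2\load(g)/u=\hO(1)$ such boxes.
\end{proof}

Each active box has the following data structure, which we construct in Section~\ref{sec:monge}.

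\begin{lemma}\label{lem:box}
For a box $\{X,X'\}$ one can build, in time $\hO(\Lambda)$, a structure that returns its value and an optimal pair in time $\hO(1)$. The insertion or deletion of a path takes time $\hO(1)$, and requires no action if the path contains or avoids each of $X$ and $X'$.
\end{lemma}

\subsection{Maintaining the Best Box}

The \emph{home} of a box is the lowest cluster that contains $X\cup X'$. It is an ancestor of $C(X)$ and $C(X')$, so its path contains or avoids each of the two segments. The box is \emph{odd} if this path contains exactly one of them, which we then call $X$, and \emph{even} otherwise.

Let $\cD$ be a set of clusters that is closed under taking ancestors. Its \emph{markers} are the first and last flexible edges on the paths of the clusters in $\cD$ and of their children. A box is \emph{touched} if its hull contains a marker.

\begin{claim}\label{clm:touch}
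If $\{X,X'\}$ is not touched, then $C(X),C(X')\notin\cD$. If in addition its home is in $\cD$, then $X$ is disjoint from $\pi(A)$, where $A$ is the highest cluster outside $\cD$ that contains $X$. The same holds for $X'$.
\end{claim}

\begin{proof}
If $C(X)\in\cD$, then $X$ contains a marker, which proves the first statement. For the second, $A$ is a child of a cluster in $\cD$, and it does not contain $X'$ because the home is in $\cD$. So the hull leaves $A$ through a boundary node. If $X$ meets $\pi(A)$, then $X\subseteq\pi(A)$, and the hull contains $X$ and all of $\pi(A)$ from $X$ to that node. Since $X$ has a flexible edge, the hull then contains the first or last flexible edge of $\pi(A)$, which is a marker.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:respect}]
Keep the even active boxes in a heap ordered by value. File each odd active box at one flexible edge $e\in X$, with an \emph{offset} equal to its value minus $\load(e)$. Let $\mathrm{key}(e)$ be the minimum of $0$ and the offsets filed at $e$. We return the better of the top of the heap and $\min_e(\load(e)+\mathrm{key}(e))$. This is the least value of a flexible edge or an active box, which suffices by Claim~\ref{clm:active}. The cut is listed by scanning the paths through the returned edges.

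We store the hulls of the active boxes in range trees, as we do the paths. By Claim~\ref{clm:active}, a set $\cD$ touches $\hO(|\cD|)$ active boxes, and we can list them within this time.

\emph{Updating a path $p$.} Let $\cD$ consist of the $O(\log N)$ clusters that have an endpoint of $p$ in their interior. Update the loads, the counters and the structures of all touched boxes, and file these boxes again. This takes $\hO(1)$ time.

Consider an untouched box. If its home is in $\cD$, then $p$ avoids both segments, by Claim~\ref{clm:touch} and \eqref{eq:top}. Otherwise $p$ meets the home in its whole path or not at all. So for an even box, $p$ contains both segments or avoids both, and the value does not change. For an odd box, $p$ avoids $X'$ and contains or avoids $X$, so the value and $\load(e)$ change by the same amount. In all cases the box remains correctly filed, and its structure needs no action.

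\emph{Changing the frame.} Call a cluster \emph{unchanged} if it and all its descendants exist with the same boundary nodes before and after Phase II. The other clusters form a set $\cD$ of size $\hO(t)$, closed under ancestors, in each of the old and new top trees. We use the markers of both sets. A segment that appears or disappears contains a marker, so only paths through markers can change their parts. There are $\hO(\Lambda t)$ such paths, and we recompute their contributions to the counters. We discard the $\hO(t)$ touched boxes, and rebuild those that are still active. This takes $\hO(\Lambda t)$ time.

Consider an untouched active box. Its segments survive by Claim~\ref{clm:touch}. Its hull survives as well, being contained in a stored path or equal to the path of an unchanged cluster. If its home is unchanged, then so is the way it is filed. Otherwise, by Claim~\ref{clm:touch} and \eqref{eq:top}, both segments avoid the paths of the old and the new home, so the box is even before and after.

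\emph{Revising the active boxes.} After each phase we discard the boxes that became inactive and build those that became active. There are $\hO(t)$ new pairs of halves. The counters change by $\hO(b+r+\Lambda t)$ in total, so by Lemma~\ref{lem:round} at most $\hO((b+r+\Lambda t)/u)$ other boxes change status. Each costs $\hO(\Lambda)=\hO(u)$, which gives the claimed total time.
\end{proof}

\subsection{Monge Minima under Unit Updates}\label{sec:monge}

The search tree on the rows below is in the spirit of \cite{OvL81,KMNS12}. The additional observation is that a unit update changes the vector of column minima by a function that is constant on each of $O(1)$ intervals.

\begin{proof}[Proof of Lemma \ref{lem:box}]
Order the flexible edges of each segment, starting from the end nearest to the other segment. A path that has flexible edges in both segments covers a prefix of each list. There are $\hO(\Lambda)$ such stored paths, since they all contain the first flexible edge of $X$. Divide the two lists into intervals, called \emph{rows} and \emph{columns}, so that each of these paths contains or avoids each interval. Initially $\hO(\Lambda)$ intervals suffice.

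Let $M(I,J)$ be the least value of a pair from row $I$ and column $J$. Then
\[
M(I,J)=\min_{e\in I}\load(e)+\min_{f\in J}\load(f)-2\nu(I,J),
\]
where $\nu(I,J)$ counts the paths that cover both $I$ and $J$. We do not store $M$, since an entry and a pair attaining it can be computed in time $\hO(1)$. As the paths cover prefixes, for $I<I'$ and $J<J'$ we have the Monge inequality
\[
M(I,J)+M(I',J')\le M(I,J')+M(I',J).
\]
For an interval $R$ of rows, let $g_R(J)=\min_{I\in R}M(I,J)$, with $g_\emptyset=\infty$. If nonempty $R$ precedes nonempty $R'$, then
\begin{equation}\label{eq:mono}
g_R(J)-g_{R'}(J)\text{ is nondecreasing in }J .
\end{equation}
To see this, apply the Monge inequality to rows $I$ and $I'$ that attain $g_R(J')$ and $g_{R'}(J)$.

Keep the rows in the leaves of a balanced search tree. By \eqref{eq:mono}, each internal node has a \emph{threshold} in the list of columns, before which its left child attains the minimum and after which its right child does. Following thresholds evaluates any $g_R(J)$ in time $\hO(1)$. A threshold is found by binary search in time $\hO(1)$ once those below it are known. In a second balanced tree, which supports range additions and a global minimum, keep the minimum of every column, up to one common additive constant. This gives the bounds for building and querying. A path that contains or avoids each segment adds a constant to all of $M$, so both trees remain valid.

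To insert or delete any other path $p$, first split $O(1)$ rows and columns so that $p$ contains or avoids each of them. Splitting a row preserves the column minima, and requires recomputing $O(\log N)$ thresholds. Splitting a column produces two columns that each differ from the old one by a constant. We shift the stored minimum by these constants, and all thresholds remain valid.

Now $p$ covers an interval $R_2$ of rows and an interval of columns. Let $R_1$ and $R_3$ be the rows before and after $R_2$. An entry changes, by $+1$ for an insertion and $-1$ for a deletion, exactly when one of its row and column is covered and the other is not. So on each of at most three intervals of columns, the update adds a constant to all entries, and a further $\epsilon\in\{1,-1\}$ to the rows of $R_2$. The entries are integers. Hence the minimum of column $J$ gains the further $\epsilon$ if
\[
g_{R_2}(J)<\min\{g_{R_1}(J),g_{R_3}(J)\}\ \text{ for }\epsilon=1,
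\qquad
g_{R_2}(J)\le\min\{g_{R_1}(J),g_{R_3}(J)\}\ \text{ for }\epsilon=-1,
\]
and otherwise gains only the constant. By \eqref{eq:mono}, the comparison with $R_1$ holds on a suffix of the columns, and the one with $R_3$ on a prefix. We find them by binary search before the loads are changed, and update the column minima by $O(1)$ range additions.

After the loads are changed, a threshold can be wrong only at a node whose rows lie partly inside and partly outside $R_2$. We recompute these $O(\log N)$ thresholds bottom-up.
\end{proof}

\appendix

\section{Standard Dynamic Tools}\label{app:tools}

\begin{proof}[Proof of Lemma \ref{lem:batch}]
Keep the edge set and the memory of the batch algorithm in persistent search trees. At a logarithmic overhead, we can then read any saved state and continue from it. Let $\omega=\lceil N^{1/d}\rceil$, $p_j=\omega^{d-j}$ and $b_j=2\omega p_j$.

For each $j\in[d]$ and each multiple $\tau$ of $p_j$, we compute a state $S_j(\tau)$ that has seen $j$ batches and represents the graph after $\tau$ updates. The states $S_j(0)$ are computed during preprocessing, and $S_1(\tau)$ is obtained by inserting all edges in one batch. For $j>1$, let $\tau'$ be the largest multiple of $p_{j-1}$ that is at most $\max\{0,\tau-p_{j-1}\}$. We obtain $S_j(\tau)$ from $S_{j-1}(\tau')$ by one batch of at most $2p_{j-1}=b_j$ updates.

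The computation of $S_j(\tau)$ is spread evenly over updates $\tau,\dots,\tau+p_j-1$, so every state is ready when it is needed. Since $p_d=1$, the state $S_d(\tau)$ is completed during update $\tau$ and gives the answer. The work per update is $\sum_j\hO(b_j/p_j)=\hO(1)$. The states derived from one $S_1(\tau)$ are needed for only $O(p_1)$ updates, after which their memory is reused.
\end{proof}

\begin{theorem}[{\cite[Corollary 6.2]{CGLNPS20}}, building on \cite{NSW17}]\label{thm:msf}
A minimum spanning forest of a dynamic weighted $n$-vertex graph can be maintained deterministically with worst-case update time $n^{o(1)}$, after almost-linear preprocessing.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:packing}]
Let $\ell_i(f)$ be the number of forests among $T_1,\dots,T_i$ that contain $f$. Let $T_{i+1}$ be the minimum spanning forest for the weights $\ell_i$, with ties broken by a fixed order. We maintain each forest by Theorem~\ref{thm:msf}, on a pool of $\hO(N)$ vertices and with parallel edges subdivided.

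Deleting an edge $e$ does not decrease $\ell_i(f)$ for any $f\ne e$. Indeed, by induction on $i$, an edge of $T_{i+1}$ either has a larger weight $\ell_i$ than before, or has the same weight and stays in $T_{i+1}$. The forests do not get larger, so at most $\ell_i(e)\le i$ other edges change their weight $\ell_i$. An insertion is the reverse of a deletion. Hence an update causes $O(k^2)$ operations of Theorem~\ref{thm:msf}.

Consider a component with edge connectivity at least $\lambda$, and let $\Phi_i=\sum_f1.1^{\ell_i(f)}$, summed over its at most $N^2$ edges. By the Nash-Williams--Tutte theorem, doubling its edges yields at least $\lambda$ edge-disjoint spanning trees. The tree of $T_{i+1}$ is minimum also for the weights $1.1^{\ell_i}$, so it has weight at most $2\Phi_i/\lambda$. Thus $\Phi_{i+1}\le(1+0.2/\lambda)\Phi_i$, and $1.1^{\ell_k(f)}\le N^2e^{0.2k/\lambda}$. Taking logarithms proves the bound.
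\end{proof}

\section{Weighted Updates}\label{app:weights}

The OMv conjecture implies the following \cite{HKNS15}: after polynomial preprocessing of an $n\times n$ Boolean matrix $M$, one cannot decide whether $u^\top Mv>0$ for $n$ online pairs of Boolean vectors in total time $O(n^{3-\epsilon})$, for any fixed $\epsilon>0$. A routine reduction transfers this to weighted minimum cut.

Take the bipartite graph of $M$ with unit weights, and add two vertices $x,y$. Given $u,v$, let $S$ be the set of rows and columns in their supports. Using $O(n)$ updates, join every vertex of $S$ to $x$, and every other row or column to $y$, by an edge of weight $n^2+1$. The cut between the two resulting stars has weight at most $n^2$, and every other cut is heavier. The minimum cut value is therefore the total degree of $S$ in the bipartite graph minus $2u^\top Mv$, which reveals $u^\top Mv$. So under the conjecture, exact minimum cut under weighted updates cannot be maintained in time $O(n^{1-\epsilon})$ per update, even with amortization.

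\end{document}
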